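\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\hdim}{\dim_{\mathrm H}}
\newcommand{\lbox}{\underline{\dim}_{\mathrm B}}
\newcommand{\ubox}{\overline{\dim}_{\mathrm B}}
\newcommand{\dist}{\mathrm{dist}}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{ques}[thm]{Questions}

\begin{document}

\title{Self-affine sets:\\ lower box dimension $<$ upper box dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A nonempty compact set $K\subset\RR^d$ is self-affine if it is the union
of its images under finitely many invertible affine contractions. It is a
long-standing problem whether the box dimension of such a set must exist.
We prove that it need not. Our example lies in $\RR^3$, its maps share one
diagonal linear part, and it satisfies $\lbox K<2.42$ and $\ubox K\ge2.5$.
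In $\RR^4$ there is a strongly separated example. For each $q\ge0$ other
than $1$ we find a self-affine measure whose $L^q$ dimension does not
exist, and for $q>1$ this measure lives in the plane. On the positive
side, we prove that $\hdim K=\lbox K=\ubox K$ for every strongly
irreducible self-affine set in the plane, with no separation hypothesis.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper compares three numbers attached to a self-affine set:
\begin{center}
Hausdorff dimension,\quad lower box dimension,\quad upper box dimension.
\end{center}
It has been known since 1984 that the first can be smaller than the other
two \cite{bedford,mcmullen}. Whether the last two always agree is a
well-known open problem; see \cite{jurga,bbflx}. We answer it in the
negative.

We begin with an informal account of the objects involved.
\begin{enumerate}
\item \emph{Box dimension} is the exponent $s$ for which a set meets about
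$\delta^{-s}$ cubes of side $\delta$. If the exponent oscillates as
$\delta\to0$, one gets a lower and an upper box dimension, and one says
that the box dimension does not exist. Oscillation is easy to arrange when
the construction of the set may change from one scale to the next.
\item A \emph{self-affine set} is built by applying the same finitely many
affine maps at every step. Its points are coded by sequences of symbols.
The problem asks whether a rule which never changes can produce a set
whose size exponent keeps changing.
\item The \emph{$L^q$ dimensions} of a measure are the analogs of box
dimension in which each cube is weighted by the $q$th power of its mass.
They exist for self-conformal measures and $q>0$, however the pieces
overlap \cite{ps}. The same existence problem arises for self-affine
measures.
\end{enumerate}

The main result is Theorem \ref{thm:main}. Here is a special case. Let
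$t=\sum_{k\ge1}10^{-k!}$, and let $K\subset\RR^3$ be generated by the maps
\[
(x,y,z)\mapsto\Bigl(\frac{x+a+tb}{3},\frac y9,\frac{z+c}{81}\Bigr)
\quad\text{and}\quad
(x,y,z)\mapsto\Bigl(\frac x3,\frac{y+w}9,\frac z{81}\Bigr),
\]
where $a,b\in\{0,1,2\}$, $c\in\{0,\ldots,80\}$ and $w\in\{1,\ldots,8\}$.
Then $\lbox K<2.42$ and $\ubox K\ge2.5$. Theorem \ref{thm:ssc} gives
examples in every dimension $d\ge3$, with pairwise disjoint pieces when
$d\ge4$. Theorem \ref{thm:Lq} settles the problem for measures.

In the other direction, Theorem \ref{thm:plane} says that in the plane all
three dimensions agree, provided the linear parts preserve no finite set
of lines. We do not settle the remaining planar cases.

\section{Related work}

Theorem \ref{thm:plane} is an analog of Simpson's theorem \cite[Theorem 4.2]{simpson} that
the entropy of a multidimensional subshift equals its Hausdorff dimension.
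It extends a theorem of Furstenberg \cite[Proposition III.1]{furst}. For
the metric which Simpson uses, entropy is the same thing as box dimension.
His proof selects disjoint blocks in the manner of Vitali, controls all
concatenations of blocks by a geometric series, and counts configurations
by counting their descriptions. This suggests a question:
\begin{quote}
How much of that argument survives when the sequences of symbols are sent
into $\RR^d$ by affine maps?
\end{quote}
In \S\ref{sec:plane} the Vitali selection and the geometric series give
the planar theorem. We apply the series to packings rather than coverings,
as in Falconer's treatment of self-similar sets \cite{falconer89}. In
\S\ref{sec:example} we count descriptions. There a small cube corresponds
to a window of digits shaped like a staircase. A large staircase is not a
concatenation of small ones, and the count turns out to oscillate.

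Box dimension was already known to exist for self-similar sets
\cite{falconer89}, for carpets and sponges \cite{bedford,mcmullen,kp}, for
certain overlapping carpets \cite{fs}, and for almost all translations
under a norm bound \cite{falconer88}. For strongly irreducible planar
systems it was known under separation hypotheses \cite{bhr,hr}. Theorem
\ref{thm:plane} removes those hypotheses, and its proof relies on
\cite{hr}.

The closest negative results known to us concern other classes of sets.
Jurga \cite{jurga} found a compact set, invariant under an expanding toral
endomorphism, whose box dimension does not exist. Banaji and Rutar
\cite{br} showed the same for attractors of infinitely many conformal
maps. Baker, Banaji, Feng, Lai and Xiong \cite{bbflx} did so for an
attractor of two bi-Lipschitz maps. None of these constructions is by a
finite system of affine maps.

Several of our tools are borrowed. Digit sets governed by the arithmetic
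of one parameter $t$ were studied by Kenyon \cite{kenyon}. The effect of
arithmetic overlaps on box dimension appears, for inhomogeneous
self-similar sets, in \cite{bfm}. The passage to subsystems which preserve
a cone follows Morris and Shmerkin \cite{ms}, and Lemma \ref{lem:prep}(c)
is a version of a lemma of Abels, Margulis and Soifer \cite{ams}.

\section{Background}

The material in this section is standard. We write
$[k]=\{0,1,\ldots,k-1\}$, and $|E|$ is the cardinality of a finite set
$E$.

\subsection{Dimensions}

A \emph{$\delta$-cube} is a set $\delta(j+[0,1)^d)$ with
$j\in\mathbb Z^d$. For bounded $E\subset\RR^d$ let $N(E,\delta)$ be the
number of $\delta$-cubes which meet $E$. The lower and upper limits of
\[
\frac{\log N(E,\delta)}{\log(1/\delta)}
\]
as $\delta\to0$ are denoted $\lbox E$ and $\ubox E$. They are unchanged if
$\delta$ is restricted to a geometric sequence. Writing $\hdim$ for
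Hausdorff dimension, we have $\hdim E\le\lbox E\le\ubox E$. See
\cite{falconerbook}.

Let $\mu$ be a compactly supported probability measure, and let $q\ge0$,
$q\ne1$. Put $S_q(\mu,\delta)=\sum_Q\mu(Q)^q$, summed over the
$\delta$-cubes of positive measure. The lower and upper limits of
\[
\frac{\log S_q(\mu,\delta)}{(q-1)\log\delta}
\]
are the \emph{lower and upper $L^q$ dimensions} $\underline D_q(\mu)$ and
$\overline D_q(\mu)$.

\subsection{Self-affine sets and measures}

A \emph{system} is a nonempty finite family $\Phi$ of invertible affine
contractions of $\RR^d$. Its \emph{attractor} is the unique nonempty
compact set $K$ with $K=\bigcup_{f\in\Phi}f(K)$. Such a set is called
\emph{self-affine}. It consists of the points
$\lim_nf_1\cdots f_n(0)$ with all $f_i\in\Phi$. If the $f_i$ are
independent and identically distributed, the law of this point is a
\emph{self-affine measure}. The system is \emph{strongly separated} if the
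sets $f(K)$ are pairwise disjoint.

An important special case is given by an invertible contracting matrix $M$
and a finite set of \emph{digits} $D\subset\RR^d$. The maps are
$v\mapsto M(v+\xi)$ for $\xi\in D$, and the attractor is
\[
K(M,D)=\Bigl\{\sum_{i=1}^\infty M^i\xi_i\Bigm|\xi_i\in D\Bigr\}.
\]

Now let $d=2$. For an affine map $g$, let $L_g$ be its linear part, and
let $\alpha(g)\ge\beta(g)$ be the singular values of $L_g$. Put
\[
\varphi^s(g)=
\begin{cases}
\alpha(g)^s&\text{if }0\le s\le1,\\
\alpha(g)\beta(g)^{s-1}=\alpha(g)^{2-s}|\det L_g|^{s-1}
 &\text{if }1\le s\le2.
\end{cases}
\]
A system is \emph{strongly irreducible} if no nonempty finite set of lines
through $0$ is preserved by all of its linear parts. It is
\emph{conformal} if its maps are all similarities for a single inner
product. It is \emph{exponentially separated} if there is $c>0$ such that,
for every $n$, the compositions along any two distinct words of length $n$
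differ by at least $c^n$ in a fixed norm on affine maps.

\begin{thm}[Hochman/Rapaport]\label{thm:hr}
Let $\Psi$ be a planar system which is strongly irreducible, exponentially
separated, not conformal, and without a common fixed point. If its
attractor has Hausdorff dimension less than $s\le2$, then
\[
\sum_{n=1}^\infty\ \sum_{f_1,\ldots,f_n\in\Psi}
\varphi^s(f_1\cdots f_n)<\infty.
\]
\end{thm}

\begin{proof}
By \cite[Theorem 1.1]{hr} the Hausdorff dimension is the minimum of $2$
and the affinity dimension. The latter is the exponent of convergence of
this series.
\end{proof}

\subsection{Rational approximation}

Fix an irrational $t\in(0,1)$ and an integer $m\ge3$. The
\emph{irrationality exponent} $\tau$ of $t$ is the supremum of those
$\sigma$ for which $|t-p/r|<r^{-\sigma}$ has infinitely many rational
solutions $p/r$. Dirichlet's theorem gives $2\le\tau\le\infty$. If
$\tau=\infty$ then $t$ is a \emph{Liouville number}, and we read $1/\tau$
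as $0$.

For an integer $B\ge3$, divide the circle $\RR/\mathbb Z$ into the $B$
arcs $[j/B,(j+1)/B)$, which we call \emph{bins}. Let $R(B)$ be the number
of bins containing a point $bt$ with $b\in[B]$.

\begin{lem}\label{lem:R}
We have
\[
\limsup_{n\to\infty}\frac{\log R(m^n)}{n\log m}=1
\quad\text{and}\quad
\liminf_{n\to\infty}\frac{\log R(m^n)}{n\log m}=\frac2\tau\,.
\]
\end{lem}

\begin{proof}
If $B\le B'$ then $R(B)\le2R(B')$. So it is enough to find the upper and
lower limits of $\log R(B)/\log B$ over all integers $B$.

Let $p/r$ be in lowest terms, and put $\eta=|t-p/r|$. The points $bt$ with
$b\in[B]$ lie in $r$ arcs of length $B\eta$. Hence
\begin{equation}\label{eq:Rup}
R(B)\le r(B^2\eta+2).
\end{equation}
We claim also that
\begin{equation}\label{eq:Rlow}
R(B)\ge\tfrac18\max(r,B^2r\eta)
\quad\text{if }r\le B\text{ and }\eta\le\frac1{rB}\,.
\end{equation}
Consider only $0\le b\le B/2$. The points $bt$ lie in $r$ equally spaced
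arcs of length $1/(2r)$, one arc for each residue of $b$ modulo $r$. A bin
meets at most two of these arcs. Within one arc the points form a
progression of step $r\eta$ with at most $B/(2r)+1\le2B/r$ terms. At most
$1/(Br\eta)+1\le2/(Br\eta)$ of its terms lie in one bin. Thus a bin
receives at most $4\min(B/r,1/(Br\eta))$ values of $b$. There are at least
$B/2$ values in all, and (\ref{eq:Rlow}) follows.

There are infinitely many $p/r$ with $\eta<r^{-2}$. For these,
(\ref{eq:Rlow}) gives $R(r)\ge r/8$. Since $R(B)\le B$, the upper limit
is $1$.

If $0<\sigma<\tau$, there are infinitely many $p/r$ with
$\eta<r^{-\sigma}$. Taking $B=\lfloor r^{\sigma/2}\rfloor$ in
(\ref{eq:Rup}) gives $R(B)\le3r$. So the lower limit is at most $2/\tau$.

Finally suppose $\tau<\sigma<\infty$. There is $c\in(0,1)$ with
$\eta\ge cr^{-\sigma}$ for all $p/r$. Given $B$, Dirichlet's theorem
supplies a fraction to which (\ref{eq:Rlow}) applies. Then
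\[
8R(B)\ge\max(r,cB^2r^{1-\sigma})\ge cB^{2/\sigma}.
\]
So the lower limit is at least $2/\tau$.
\end{proof}

\begin{lem}\label{lem:spread}
For infinitely many $n$, every interval of length $m^{-n}$ contains $a+tb$
for at most $4m$ pairs $(a,b)\in[m^n]^2$.
\end{lem}

\begin{proof}
Take $p/r$ in lowest terms with $r$ large and $|t-p/r|<r^{-2}$. Choose $n$
with $r\le m^n<mr$. If $0<|b-b'|\le r/2$, the distance from $(b-b')t$ to
the integers exceeds $1/(2r)\ge m^{-n}/2$. So among values of $b$ in a
range of length $r/2$, at most two can contribute to a given interval of
length $m^{-n}$. Now $[m^n]$ is covered by $2m$ such ranges, and each $b$
contributes with at most one $a$.
\end{proof}

\section{Hausdorff = lower box = upper box}\label{sec:plane}

This section contains the positive result. We first recall the
self-similar case. It shows the method in its simplest form, and it will
be needed below.

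\begin{thm}[Falconer 1989]\label{thm:similar}
If $K$ is the attractor of a system of similarities, then
$\hdim K=\ubox K$.
\end{thm}

\begin{proof}
Let $\lambda$ be the least contraction ratio, and let $U$ be a closed ball
which every map sends into itself. Given $\delta<1$, stop each infinite
word as soon as the ratio of the composition is at most $\delta$. The
resulting maps $g$ have ratios in $(\lambda\delta,\delta]$, and the balls
$g(U)$ cover $K$. Take a maximal subfamily $H$ whose balls are pairwise
disjoint. Every ball meets a chosen one, so $N(K,\delta)\le C|H|$ with $C$
independent of $\delta$.

The system $H$ is strongly separated, and its attractor lies in $K$. By
Moran's formula \cite{falconerbook} the dimension $s$ of that attractor
satisfies $|H|(\lambda\delta)^s\le1$. Therefore
$N(K,\delta)\le C(\lambda\delta)^{-\hdim K}$.
\end{proof}

For affine maps the sets $g(U)$ are thin ellipses, and two which cross
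need not be close to each other. We therefore make the selection in the
space of positions and directions.

\begin{thm}\label{thm:plane}
Let $K\subset\RR^2$ be the attractor of a strongly irreducible system
$\Phi$. Then $\hdim K=\lbox K=\ubox K$.
\end{thm}

\begin{proof}
If $\Phi$ has a common fixed point, then $K$ is a singleton. If $\Phi$ is
conformal, Theorem \ref{thm:similar} applies after a linear change of
coordinates. We exclude both cases.

Let $\Gamma$ be the monoid generated by $\Phi$, and let $U$ be a closed
disc which every map of $\Phi$ sends into itself. Through its linear part,
each $g\in\Gamma$ acts on the space $\PP$ of lines through $0$. We
represent lines by unit vectors and use the metric
$\dist(w,w')=|\det(w,w')|$. Then
\begin{equation}\label{eq:proj}
\dist(gw,gw')=\frac{\alpha(g)\beta(g)}{|L_gw|\,|L_gw'|}\,\dist(w,w').
\end{equation}

\begin{lem}\label{lem:prep}
There are a closed arc $J\subset\PP$, contractions
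$\psi_1,\psi_2,\psi_3\in\Gamma$, a finite set of contractions
$F\subset\Gamma$, and $c\in(0,1)$ with the following properties.
\begin{enumerate}
\item[(a)] $\psi_1J,\psi_2J,\psi_3J$ are pairwise disjoint subsets of $J$.
\item[(b)] The system $\{\psi_1,\psi_2\}$ is strongly irreducible, is not
conformal, and has no common fixed point.
\item[(c)] For each $g\in\Gamma$ there are $f,f'\in F$ such that
$h=fgf'$ satisfies
\begin{equation}\label{eq:good}
hJ\subseteq J\quad\text{and}\quad
|L_hw|\ge c\,\alpha(h)\text{ for all }w\in J.
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
We first note that
\begin{equation}\label{eq:move}
\text{for finite }E,E'\subset\PP\text{ there is }g\in\Gamma
\text{ with }gE\cap E'=\emptyset.
\end{equation}
Indeed, the Zariski closure of $\{L_g\mid g\in\Gamma\}$ in
$\mathrm{GL}_2(\RR)$ is a group \cite[Chapter 6]{bq}, and it has no finite
orbit in $\PP$. By Neumann's lemma \cite{neumann}, a group without finite
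orbits can move any finite set off any other. The condition
$LE\cap E'=\emptyset$ is Zariski open in $L$, so some $L_g$ satisfies it.

The matrices $|\det L_g|^{-1/2}L_g$ form an unbounded set. Otherwise their
closure would be a compact group, and $\Phi$ would be conformal. Hence
some sequence $L_{g_k}/\alpha(g_k)$ tends to a matrix $\pi$ of rank one.
By (\ref{eq:move}) some $g\in\Gamma$ moves the image of $\pi$ off its
kernel, so that $L_g\pi$ has nonzero trace. For large $k$, the linear part
of $\gamma=gg_k$ then has real eigenvalues of different moduli. Let
$u\in\PP$ be the eigenline of the larger modulus and $v$ the other
eigenline. Let $x_0\in\RR^2$ be the fixed point of $\gamma$. The powers of
$\gamma$ converge to $u$ uniformly on compact subsets of
$\PP\setminus\{v\}$.

Next we find $e\in\Gamma$ with
\[
e\{u,v\}\cap\{u,v\}=\emptyset\quad\text{and}\quad e(x_0)\ne x_0.
\]
Take $f_0\in\Phi$ with $f_0(x_0)\ne x_0$. Take $g\in\Gamma$ which moves
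$\{u,v,f_0u,f_0v\}$ off $\{u,v\}$. The maps $g$ and $gf_0$ cannot both fix
$x_0$, so one of them serves as $e$.

Let $J$ be a closed arc with $u$ in its interior, containing neither $v$
nor $e^{-1}v$. Fix $j$ so large that the three distinct lines $u$,
$\gamma^jeu$, $\gamma^{j+1}eu$ are interior to $J$. Put
\[
\psi_1=\gamma^k,\qquad\psi_2=\gamma^je\gamma^ke,\qquad\psi_3=\gamma\psi_2.
\]
As $k\to\infty$ the arcs $\psi_iJ$ shrink to those three lines. This gives
(a) for large $k$.

The map $\psi_1$ is not a similarity for any inner product. Its only fixed
point is $x_0$, and every finite set of lines which it preserves lies in
$\{u,v\}$. As $k\to\infty$, both $\psi_2u$ and $\psi_2v$ tend to
$\gamma^jeu\notin\{u,v\}$, while $\psi_2(x_0)$ tends to
$\gamma^je(x_0)\ne x_0$. This gives (b) for large $k$.

For (c), put $4\eta=\min(\dist(u,eu),\dist(v,e^{-1}v))$. Choose $l$ so
large that
\begin{itemize}
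\item $\gamma^lJ$ and $e\gamma^lJ$ have diameter at most $\eta^3$;
\item $\gamma^l$ maps $\{w\mid\dist(w,v)\ge\eta\}$ into $J$;
\item $\gamma^le$ maps $\{w\mid\dist(w,e^{-1}v)\ge\eta\}$ into $J$.
\end{itemize}
Let $F=\{\gamma^l,e\gamma^l,\gamma^le\}$. Given $g$, let $g^-$ be a line
with $|L_gg^-|=\beta(g)$, so that $|L_gw|\ge\alpha(g)\dist(w,g^-)$ for all
$w$. One of $u,eu$ is at distance at least $2\eta$ from $g^-$. Hence for
one $f'\in\{\gamma^l,e\gamma^l\}$, the arc $f'J$ is at distance at least
$\eta$ from $g^-$. By (\ref{eq:proj}) the diameter of $gf'J$ is at most
$\eta$. So $gf'J$ is at distance at least $\eta$ from one of $v,e^{-1}v$,
and the corresponding $f\in\{\gamma^l,\gamma^le\}$ maps it into $J$.
Finally, for $w\in J$ we have
\[
|L_hw|\ge\eta\,\beta(f)\beta(f')\,\alpha(g)
\ge\eta\,\beta(f)\beta(f')\,\alpha(h).\qedhere
\]
\end{proof}

Call a contraction $h\in\Gamma$ \emph{good} if it satisfies
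(\ref{eq:good}). Whenever $hJ\subseteq J$, the \emph{cell} of $h$ is the
compact set $h(U)\times hJ\subseteq U\times J$.

There is nothing to prove if $\hdim K=2$. So fix $s$ with
$\hdim K<s\le2$. Our goal is $\ubox K\le s$.

\begin{lem}\label{lem:series}
Put $\kappa=(c\,\beta(\psi_3))^2$. If $H$ is a nonempty finite set of good
maps with pairwise disjoint cells, then
$\sum_{h\in H}\varphi^s(h)<1/\kappa$.
\end{lem}

\begin{proof}
Consider the system
\[
\Psi=\{h\psi_3,\ h\psi_1\psi_3,\ h\psi_2\psi_3\mid h\in H\}.
\]
Its attractor lies in $K$. The group which it generates contains
$\psi_3^{-1}\psi_1\psi_3$ and $\psi_3^{-1}\psi_2\psi_3$. By (b), $\Psi$ is
therefore strongly irreducible, not conformal, and without a common fixed
point.

By (a) the cells of the maps in $\Psi$ are pairwise disjoint. Each of
these maps acts on $\RR^2\times\PP$ with a Lipschitz inverse. Fix a point
of $U\times J$, and let $g,g'$ be the compositions along two distinct
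words of length $n$ in $\Psi$. Looking at the first letter where the words
differ, we see that $g$ and $g'$ send our point to points at distance at
least $c_1^n$. On the other hand, that distance is at most
$C\|g-g'\|/\beta(g)$, because
\[
\dist(gw,g'w)\le\|L_g-L_{g'}\|/|L_gw|.
\]
Also $\beta(g)\ge c_2^n$. Here $c_1,c_2,C>0$ do not depend on the words or
on $n$. So $\Psi$ is exponentially separated, and Theorem \ref{thm:hr}
applies to it.

Now let $g=h_1\psi_3\cdots h_n\psi_3$ with all $h_i\in H$. Every factor
maps $J$ into itself, so (\ref{eq:good}) gives
$\alpha(g)\ge\prod_ic\,\beta(\psi_3)\alpha(h_i)$. Determinants are
multiplicative, and $|\det L_{\psi_3}|\ge\beta(\psi_3)^2$. Hence
$\varphi^s(g)\ge\prod_i\kappa\,\varphi^s(h_i)$. Summing over all such
concatenations, we get
\[
\sum_{n=1}^\infty\Bigl(\kappa\sum_{h\in H}\varphi^s(h)\Bigr)^n<\infty,
\]
which proves the lemma.
\end{proof}

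It remains to make the Vitali selection. Below, constants and the
constants implied by $\lesssim$, $\gtrsim$, $\asymp$ depend only on
$\Phi$, $U$, $s$ and the data of Lemma \ref{lem:prep}.

Let $0<\delta<1/2$. Define the \emph{size} of $g$ to be $\alpha(g)$ if
$s\le1$, and $\beta(g)$ if $s>1$. Stop each infinite word as soon as the
size of the composition is at most $\delta$. This gives finitely many maps
$g$, each of size $\asymp\delta$, and the sets $g(U)$ cover $K$. For each
such $g$, let $\rho$ be the least of $\delta,2\delta,4\delta,\ldots$ which
is at least $\alpha(g)$. Choose a good map $h=fgf'$ by (c). For either
definition of size we have
\begin{equation}\label{eq:shape}
\alpha(h)\asymp\rho,\qquad\beta(h)\le\delta,\qquad
\varphi^s(h)\gtrsim\rho\,\delta^{s-1}.
\end{equation}
Sort the maps $g$ into classes according to $(\rho,f,f')$. There are
$\lesssim\log(1/\delta)$ classes. Fix one class $G$.

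Let $T_C(x,\ell)$ be the $C\rho\times C\delta$ rectangle centered at $x$
whose first side has direction $\ell$. Let $g\in G$ and $h=fgf'$. For a
vector $\zeta$ and $w\in J$, the component of $L_h\zeta$ perpendicular to
$L_hw$ has length
\[
\frac{|\det(L_h\zeta,L_hw)|}{|L_hw|}\le\frac{\beta(h)|\zeta|}{c}\,.
\]
The set $f'^{-1}(U)$ contains $U$ and has diameter $\lesssim1$. So there
is a constant $C$ such that
\begin{equation}\label{eq:tube}
h(U)\subseteq fg(U)=h(f'^{-1}(U))\subseteq T_C(x,\ell)
\end{equation}
for every $(x,\ell)$ in the cell of $h$. Moreover $hJ$ has diameter
$\lesssim\delta/\rho$, by (\ref{eq:proj}), (\ref{eq:good}) and
(\ref{eq:shape}).

Let $H$ be a maximal subset of $\{fgf'\mid g\in G\}$ with pairwise
disjoint cells, and mark one point in each of these cells. For any
$g\in G$, the cell of $fgf'$ shares a point $(x,\ell)$ with the cell of
some $h_1\in H$. Let $(x_1,\ell_1)$ be the marked point of that cell. Then
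$x\in T_C(x_1,\ell_1)$ and $\dist(\ell,\ell_1)\lesssim\delta/\rho$. By
(\ref{eq:tube}) it follows that $fg(U)\subseteq T_{C'}(x_1,\ell_1)$ for a
constant $C'$.

Thus $\bigcup_{g\in G}fg(U)$ is covered by $|H|$ rectangles, each of which
meets $\lesssim\rho/\delta$ of the $\delta$-cubes. We apply the Lipschitz
map $f^{-1}$, and then (\ref{eq:shape}) and Lemma \ref{lem:series}, to get
\[
N\Bigl(\bigcup_{g\in G}g(U),\delta\Bigr)\lesssim|H|\,\frac\rho\delta
\lesssim\delta^{-s}\sum_{h\in H}\varphi^s(h)\lesssim\delta^{-s}.
\]
Summing over the classes gives
$N(K,\delta)\lesssim\delta^{-s}\log(1/\delta)$. Hence $\ubox K\le s$, and
Theorem \ref{thm:plane} follows.
\end{proof}

\section{Lower box $<$ upper box}\label{sec:example}

This section does not depend on \S\ref{sec:plane}. Let $m\ge3$ be an
integer, and let $t\in(0,1)$ be irrational with irrationality exponent
$\tau$. Put
\begin{align*}
M&=\mathrm{diag}(m^{-1},m^{-2},m^{-4}),\\
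D_1&=\{(a+tb,\,0,\,c)\mid a,b\in[m],\ c\in[m^4]\},\\
D_2&=\{(0,\,w,\,0)\mid w\in[m^2]\},\\
D_3&=\{(a,\,0,\,0)\mid a\in[m]\}\subset D_1.
\end{align*}
Let $D=D_1\cup D_2$ and $K=K(M,D)$. We also put
\[
\theta=\frac{(m^4+m^2-1)(2m^2-1)}{m^6}
\quad\text{and}\quad
\epsilon_m=\frac{\log\theta}{4\log m}\,.
\]
Since $1<\theta<3$, we have $0<\epsilon_m<1/4$, and $\epsilon_m\to0$ as
$m\to\infty$.

The idea is as follows. At resolution $m^{-4n}$ the three coordinates see
the first $4n$, $2n$ and $n$ digits respectively. To produce many points,
one uses $D_1$ in the first $n$ places, $D_2$ in the next $n$, and $D_3$
in the next $2n$. The middle block contributes nothing to the first
coordinate. This leaves room to distinguish the numbers $a+tb$ produced by
the first block. How many of them can be distinguished depends on how
close $t$ is to a rational number at that scale.

\begin{lem}\label{lem:upper}
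For all $n\ge1$ we have $N(K,m^{-4n})\le32\,\theta^nm^{9n}R(m^n)$.
\end{lem}

\begin{proof}
Put $\delta=m^{-4n}$. Consider a point $(x,y,z)=\sum_iM^i\xi_i$ with
digits $\xi_i=(x_i,y_i,z_i)\in D$. We can write
\[
\sum_{i=1}^nx_im^{-i}=m^{-n}(a+tb)\quad\text{with }a,b\in[m^n].
\]
We describe the point by three pieces of data.
\begin{enumerate}
\item The pairs $(y_i,z_i)$ for $i\le n$. There are $(m^4+m^2-1)^n$
possibilities.
\item The pairs $(x_i,y_i)$ for $n<i\le2n$. There are $(2m^2-1)^n$
possibilities.
\item The interval $m^{-n}[j,j+1)$, with $j$ an integer, which contains
$a+tb$. Since $0\le a+tb<2m^n$ and $a+tb\equiv tb$ modulo $1$, there are
at most $2m^nR(m^n)$ possibilities.
\end{enumerate}
The description determines $y_1,\ldots,y_{2n}$ and $z_1,\ldots,z_n$. So it
confines each of $y$ and $z$ to an interval of length $\delta$. It also
confines $\sum_{i\le2n}x_im^{-i}$ to an interval of length $m^{-2n}$. As
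$0\le x_i\le2(m-1)$, it confines $x$ to an interval of length $3m^{-2n}$.

The points with a given description therefore meet at most
$4(3m^{2n}+1)\le16m^{2n}$ of the $\delta$-cubes. Multiplying by the number
of descriptions gives the stated bound.
\end{proof}

\begin{lem}\label{lem:lower}
For all $n\ge1$ we have $N(K,m^{-4n})\ge\frac13m^{9n}R(m^n)$.
\end{lem}

\begin{proof}
Again put $\delta=m^{-4n}$. As $(\xi_1,\ldots,\xi_{4n})$ runs through
$D_1^n\times D_2^n\times D_3^{2n}$, we have
\begin{equation}\label{eq:points}
\sum_{i=1}^{4n}M^i\xi_i=
\bigl(m^{-n}(a+tb)+a'\delta,\ w\delta,\ c\delta\bigr),
\end{equation}
where each choice of $a,b\in[m^n]$, $a',w\in[m^{2n}]$ and $c\in[m^{4n}]$
occurs exactly once. These points belong to $K$, because $0\in D$.

Among the $R(m^n)$ occupied bins we can choose at least one third so that
no two are adjacent on the circle. Taking one $b$ for each chosen bin, we
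get a set $E\subseteq[m^n]$ with $|E|\ge R(m^n)/3$. The numbers $a+tb$
with $a\in[m^n]$ and $b\in E$ are pairwise at least $m^{-n}$ apart.

Since $0\le a'\delta\le m^{-2n}-\delta$, any two of the points
(\ref{eq:points}) with $b\in E$ differ by at least $\delta$ in some
coordinate. So they lie in different $\delta$-cubes. Their number is
$m^{9n}|E|$.
\end{proof}

\begin{thm}\label{thm:main}
The self-affine set $K\subset\RR^3$ satisfies
\[
\frac52\le\ubox K\le\frac52+\epsilon_m
\quad\text{and}\quad
\frac94+\frac1{2\tau}\le\lbox K\le\frac94+\frac1{2\tau}+\epsilon_m.
\]
In particular, its box dimension does not exist if $t$ is a Liouville
number and $m\ge3$. The same is true if $\tau>2$ and $m$ is sufficiently
large.
\end{thm}

\begin{proof}
Take logarithms in Lemmas \ref{lem:upper} and \ref{lem:lower}, divide by
$4n\log m$, and apply Lemma \ref{lem:R}.
\end{proof}

For $m=3$ we have $\theta=1513/729$ and $\epsilon_3<0.17$. This gives the
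example in the introduction. The pieces of $K$ overlap, but one more
coordinate pulls them apart.

\begin{thm}\label{thm:ssc}
For every $d\ge3$ there is a self-affine set in $\RR^d$ whose box
dimension does not exist, and whose maps share one diagonal linear part.
For $d\ge4$ the system can be taken to be strongly separated.
\end{thm}

\begin{proof}
For $d=3$ take $K$ with $m=3$ and $t$ a Liouville number. List its $737$
digits as $\xi^{(j)}$, $j\in[737]$. Let $K'\subset\RR^4$ be the attractor
with matrix $\mathrm{diag}(M,3^{-100})$ and digits $(\xi^{(j)},2j)$. The
last coordinate of the $j$th piece of $K'$ lies in $3^{-100}[2j,2j+1]$, so
the pieces are disjoint.

The set $K'$ projects onto $K$, hence $\ubox K'\ge2.5$. Also
$K'\subseteq K\times C$, where $C\subset\RR$ is a self-similar set of box
dimension $\log737/(100\log3)<0.07$. Since
$N(K',\delta)\le N(K,\delta)N(C,\delta)$, we get $\lbox K'<2.49$.

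For $d>4$ take the product of $K'$ with $d-4$ middle-thirds Cantor sets.
The product system is strongly separated, and both box dimensions increase
by $(d-4)\log2/\log3$.
\end{proof}

We turn to measures. The counterpart of $L^q$ dimension at $q=1$ is
entropy dimension. It exists for every self-affine measure, because these
measures are exact dimensional \cite{feng}. No other nonnegative exponent
has this property.

\begin{thm}\label{thm:Lq}
Let $q\ge0$ and $q\ne1$. There is a self-affine measure $\mu$ with
$\underline D_q(\mu)<\overline D_q(\mu)$. It can be found in $\RR^3$ if
$q<1$, and in $\RR^2$ if $q>1$.
\end{thm}

\begin{proof}
Let $t$ be a Liouville number.

Suppose first that $q<1$, and put $\delta=m^{-4n}$. Let $\mu$ be the
self-affine measure on $K$ whose digit distribution is the average of the
uniform distributions on $D_1$, $D_2$ and $D_3$. H\"older's inequality
gives $S_q(\mu,\delta)\le N(K,\delta)^{1-q}$. So Theorem \ref{thm:main}
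gives
\[
\underline D_q(\mu)\le\frac94+\epsilon_m.
\]
Now take $n$ as in Lemma \ref{lem:spread}. Define $\nu$ in the same way as
$\mu$, except that the first $4n$ digits are uniform on
$D_1^n\times D_2^n\times D_3^{2n}$. Then $\mu\ge3^{-4n}\nu$.

Suppose the point (\ref{eq:points}) lies in a given translate of a
$\delta$-cube. Then $w$ and $c$ are determined, $a+tb$ is confined to an
interval of length $m^{-n}$, and $(a,b)$ determines $a'$. So at most $4m$
of the $m^{10n}$ choices have this property. Conditioning on the later
digits, we get $\nu(Q)\le4m\cdot m^{-10n}$ for every $\delta$-cube $Q$.
Hence
\[
S_q(\mu,\delta)\ge3^{-4nq}S_q(\nu,\delta)
\ge3^{-4nq}\bigl(m^{10n}/(4m)\bigr)^{1-q},
\]
and so
\[
\overline D_q(\mu)\ge\frac52-\frac{q\log3}{(1-q)\log m}\,.
\]
For large $m$ this exceeds $9/4+\epsilon_m$.

Suppose next that $q>1$, and put $\delta=m^{-2n}$. Delete the third
coordinate. This leaves the matrix $\mathrm{diag}(m^{-1},m^{-2})$ and the
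digit sets
\[
D_1'=\{(a+tb,0)\mid a,b\in[m]\},\qquad D_2'=\{(0,w)\mid w\in[m^2]\}.
\]
Let $\mu$ be the planar self-affine measure whose digits are uniform on
$D_1'\cup D_2'$, a set with $2m^2-1$ elements.

The first $n$ digits contribute a vector $(m^{-n}(a+tb),w\delta)$, where
$a,b\in[m^n]$ and $w\in[m^{2n}]$. The triple $(a,b,w)$ determines those
digits. For $n$ as in Lemma \ref{lem:spread}, conditioning on the later
digits gives $\mu(Q)\le4m(2m^2-1)^{-n}\le4m\delta$ for every
$\delta$-cube $Q$. Hence $S_q(\mu,\delta)\le(4m\delta)^{q-1}$, and so
$\overline D_q(\mu)\ge1$.

Now let $n$ be arbitrary. With probability at least $4^{-n}$, the first
$n$ digits lie in $D_1'$ and the next $n$ lie in $D_2'$. The resulting
point then lies in
\[
\bigl(m^{-n}(a+tb)+[0,2\delta]\bigr)\times[0,\delta]
\]
for some $a,b\in[m^n]$. By item 3 in the proof of Lemma \ref{lem:upper},
these sets together meet at most $12m^nR(m^n)$ of the $\delta$-cubes.
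H\"older's inequality gives
\[
S_q(\mu,\delta)\ge4^{-nq}\bigl(12m^nR(m^n)\bigr)^{1-q}.
\]
By Lemma \ref{lem:R} we conclude that
\[
\underline D_q(\mu)\le\frac12+\frac{q\log2}{(q-1)\log m}\,.
\]
This is less than $1$ once $m>4^{q/(q-1)}$.
\end{proof}

\begin{ques}
{\ }
\begin{enumerate}
\item Does every planar self-affine set have a box dimension? By Theorem
\ref{thm:plane}, only systems which preserve a finite set of lines remain
to be considered.
\item Is there a strongly separated system in $\RR^3$ whose attractor has
no box dimension?
\item Does Theorem \ref{thm:plane} extend to $\RR^d$, for systems which
preserve no finite union of proper nonzero subspaces?
\end{enumerate}
\end{ques}

\end{document}
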